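\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\PCSP}{PCSP}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\bv}{\mathbf v}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bp}{\mathbf p}
\newcommand{\bs}{\mathbf s}
\newcommand{\bz}{\mathbf z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Add}{\mathsf{Add}}
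\newcommand{\Sum}{\mathsf{Sum}}
\newcommand{\Left}{\mathsf{Left}}
\newcommand{\Right}{\mathsf{Right}}
\newcommand{\Link}{\mathsf{Link}}

\title{Robust Satisfiability of Promise CSPs:\\ Arbitrarily Slow Loss and Undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A robust algorithm for a promise CSP (PCSP) violates only an $f(\eps)$ fraction of the constraints of a $(1-\eps)$-satisfiable instance, where the loss $f(\eps)$ tends to $0$ with $\eps$. We study which PCSPs are robust and how large their loss can be. Under the Unique Games conjecture, we prove the following.
\begin{itemize}
\item To every Diophantine equation we attach a finite template whose optimal loss is $\nu(\eps^{-\Theta(1)})^{-3+o(1)}$. Here $\nu(N)$ counts the values that the first unknown takes in integer solutions of size at most $N$.
\item The loss of a robust PCSP can tend to $0$ more slowly than any given computable function. The optimal losses include $(\log\log(1/\eps))^{-3+o(1)}$, its analogue for every iterated logarithm, and $(\log^*(1/\eps))^{-3+o(1)}$. The strongest lower bounds previously known to us for robust templates were of order $1/\log(1/\eps)$.
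\item Whether a PCSP is robust is undecidable, and in fact $\Pi^0_2$-complete, even among templates decided by the basic linear program. Hence robustness is not equivalent to being decided by the basic SDP, as Brakensiek, Guruswami, and Sandeep had conjectured, or by any other fixed computable relaxation.
\end{itemize}
As statements about integrality gaps of the basic SDP, all of these results are unconditional. The main tool is a multiplication test over a fixed finite alphabet for integers of unbounded size.
\end{abstract}

\tableofcontents

\section{Introduction}

Zwick~\cite{Zwi98} asked which constraint satisfaction problems (CSPs) remain solvable when a few constraints are corrupted. An algorithm is \emph{robust with loss $f$} if, whenever some assignment violates at most an $\eps$ fraction of the constraints, it finds one that violates at most an $f(\eps)$ fraction, and $f(\eps)\to0$ as $\eps\to0$. For CSPs the answer is clean. Confirming a conjecture of Guruswami and Zhou~\cite{GZ12}, Barto and Kozik~\cite{BK16} proved that the robust CSPs are those of bounded width, unless $\mathrm P=\mathrm{NP}$. This criterion is decidable, and it comes with a universal rate: loss $O(\log\log(1/\eps)/\log(1/\eps))$ is always achievable. Horn-SAT, whose loss is $\Omega(1/\log(1/\eps))$ under the Unique Games conjecture (UGC)~\cite{Kho02,GZ12}, is essentially the worst case. Smaller losses are studied in~\cite{DK13,DKK19}.

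In a \emph{promise CSP} (PCSP)~\cite{AGH17,BG21,BBKO21}, each constraint has a strong and a weak form. The promise concerns the strong forms, and the algorithm is judged on the weak ones. Brakensiek, Guruswami, and Sandeep (BGS)~\cite{BGS25} asked which PCSPs are robust. They conjectured that these are exactly the PCSPs decided by the basic semidefinite program (SDP), which would again be a clean answer. They also gave robust algorithms for Boolean templates with Majority or Alternating Threshold polymorphisms.

Brakensiek, Ciardo, Guruswami, Potechin, and \v{Z}ivn\'y~\cite{BCGPZ26} then determined the loss in these two cases. It is $O(\sqrt\eps)$ for Majority, which is tight. For Alternating Threshold they proved a lower bound of $\Omega(1/\log(1/\eps))$, within a factor $\log\log(1/\eps)$ of the BGS algorithm. They also showed that gadget reductions preserve robustness at the cost of a polynomial change in $\eps$. Further robust hardness results for Boolean PCSPs appear in~\cite{MRH26}, and the dependence of the loss on the arity is studied in~\cite{PEM26}.

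In all of these results the losses look like those of ordinary CSPs: polynomial in $\eps$, or about $1/\log(1/\eps)$. This leaves two basic questions. Is there a usable criterion for a PCSP to be robust? Does every robust PCSP obey some universal bound on its loss? We answer both in the negative.

\subsection{Our Results}

The hardness statements below assume the UGC and $\mathrm{NP}\not\subseteq\mathrm{BPP}$; we call these the \emph{standard assumptions}. A proof of the UGC has recently been announced~\cite{Ope26}. We use the assumptions only to turn integrality gaps into hardness.

\medskip\noindent\textbf{The loss counts integer solutions.}
For a polynomial $F(s,w_1,\dots,w_r)$ with integer coefficients, let
\[
S_F(N):=\{s\in\Z: F(s,w)=0\text{ for some }w\in\Z^r\text{ with }|s|,|w_1|,\dots,|w_r|\le N\}
\]
and $\nu_F(N):=|S_F(N)|$.

\begin{theorem}[Main theorem]\label{thm:main}
From $F$ one can compute a finite PCSP template $\Gamma_F$, with a strong domain of size $36$, that has the following properties.
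\begin{enumerate}
\item There is $c>0$ such that a randomized algorithm for $\PCSP(\Gamma_F)$, running in time polynomial in the instance size and $1/\eps$, has loss $O_F(m^{-3}\log^6m)$, where $m=2+\nu_F(\eps^{-c})$.
\item For every $\eps\in(0,1/2)$ there is an instance of SDP value at least $1-\eps$ in which every assignment violates an $\Omega((1+\nu_F(1/\eps))^{-3})$ fraction of the weak constraints. The implied constant is absolute.
\item If $F$ has an integer zero, then the basic linear program decides $\PCSP(\Gamma_F)$.
\end{enumerate}
\end{theorem}

By Raghavendra's theorem~\cite{Rag08}, part 2 rules out loss below a constant times $(1+\nu_F(2/\eps))^{-3}$. In particular, under the standard assumptions, $\Gamma_F$ is robust if and only if $\nu_F$ is unbounded.

\medskip\noindent\textbf{No universal rate.}
Solutions of Diophantine equations can be very sparse. Write $\log^{(j)}$ for the $j$-fold iterated logarithm.

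\begin{theorem}[Slow loss]\label{thm:slow}
Under the standard assumptions, the following hold.
\begin{enumerate}
\item For each $j\ge1$, some robust PCSP has optimal loss $(\log^{(j)}(1/\eps))^{-3+o(1)}$. Some robust PCSP has optimal loss $(\log^*(1/\eps))^{-3+o(1)}$.
\item Let $g$ be any computable nonincreasing sequence of positive rationals that tends to $0$. Then some robust PCSP has, for every large $k$, no polynomial-time algorithm with loss $g(k)$ at $\eps=1/k$.
\end{enumerate}
\end{theorem}

Part 2 is best possible, since the loss of every robust PCSP is bounded by some computable function that tends to $0$ (Proposition~\ref{prop:fold}).

\medskip\noindent\textbf{No effective criterion.}
Recall that $\Pi^0_2$ is the level of the arithmetical hierarchy for which ``this Turing machine accepts infinitely many inputs'' is complete.

\begin{theorem}[Undecidability]\label{thm:undec}
Under the standard assumptions, the set of robust PCSP templates is $\Pi^0_2$-complete. It remains $\Pi_2^0$-hard among templates decided by the basic linear program. Among such templates, it is also undecidable to distinguish those with loss $\eps^{\Omega(1)}$ from those that are not robust.
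\end{theorem}

The simplest case $F(s)=s$ of Theorem~\ref{thm:main} already contradicts the BGS conjecture. Theorem~\ref{thm:undec} shows that replacing the SDP by another relaxation cannot repair it. Failure of a computable relaxation is witnessed by a finite instance, so being decided by it is a $\Pi^0_1$ property. Neither robustness nor its absence has finite certificates.

The closest earlier undecidability result that we know is due to Larrauri~\cite{Lar25}. He showed, using tiling problems, that one cannot decide whether the basic linear program, the affine relaxation, or their combination solves a given PCSP. That work concerns exact satisfiability. A tiling of a large grid can be cut into small pieces by deleting few constraints, so our setting needs a different encoding.

\subsection{Technical Overview}

\paragraph{Coloring with solutions.}
Suppose that we must color a nearly $3$-colorable graph with few monochromatic edges. With $m$ colors, SDP rounding leaves about an $m^{-3}$ fraction of the edges monochromatic, and this is optimal. With infinitely many colors the problem is therefore robust. We build a \emph{finite} template that behaves like this problem with the values of $s$ in solutions of $F=0$ as colors. The twist is that a color can be used at noise level $\eps$ only if its solution has size $\eps^{-O(1)}$.

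\paragraph{Integers as frequencies.}
A fixed alphabet cannot hold a large integer $n$, so we spread $n$ over many variables. Each of them carries a bit whose SDP bias is some $x\in[0,1]$, and its weak value records $nx \bmod 1$ to constant accuracy. Linear equations among bits become approximate linear equations among weak values. A linearity test then recovers $n$ exactly. A bit of bias at most $\eps$ can be constrained to equal $0$ at cost $\eps$, and such constraints force $|n|<1/\eps$. The plan follows the Hadamard-code PCP of~\cite{ALMSS98}, with the integers in place of a finite field. Rounding by periodic functions of the bias appears in~\cite{BG19}.

\paragraph{Testing multiplication.}
The values $n_ix$ and $n_jy$ modulo $1$ do not determine anything useful about $n_in_j$. We therefore also record $\lfloor n_ix\rfloor\, n_jy\bmod 1$, which is a generalized polynomial in the sense of~\cite{BL07}. It is additive in $y$. In $x$ it is additive up to a carry, and the carry can be read from the other weak values. As $x$ goes once around the circle, the carries add up to $n_i$, which certifies the product $n_in_j$. Soundness holds because the carry function of addition modulo $L$ is far from every coboundary.

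\paragraph{From biases to vectors.}
An SDP solution gives a bit a whole vector, and an assignment may depend on more than its bias. We remove this freedom by adding the weak values of two bits that have equal biases and opposite noise vectors. Two such bits usually cannot occur in one constraint. Nevertheless, we show that every additive relation among these formal sums follows from at most $17$ legal constraints. This reduces the analysis to functions on $\Z_L$.

\subsection{Paper Outline}

Section~\ref{sec:prelim} collects definitions and cited results. Section~\ref{sec:template} defines $\Gamma_F$ and proves part 3 of Theorem~\ref{thm:main}. Parts 1 and 2 are proved in Sections~\ref{sec:alg} and~\ref{sec:gap}. Section~\ref{sec:cons} derives Theorems~\ref{thm:slow} and~\ref{thm:undec}, and Section~\ref{sec:concl} lists open questions.

\section{Notation and Preliminaries}\label{sec:prelim}

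We write $\T=\R/\Z$ and $\Z_L=\Z/L\Z$. The distance from $\theta$ to the nearest integer is $\|\theta\|$, and the Euclidean norm is $\|\cdot\|_2$. We fix unit vectors $\bs_1,\bs_2,\bs_3\in\R^2$ with pairwise inner products $-1/2$.

\subsection{Promise CSPs}

A \emph{template} $\Gamma$ consists of finite sets $A,B$ and finitely many pairs of relations $P\subseteq A^k$, $Q\subseteq B^k$, such that a single map $A\to B$ sends each $P$ into its $Q$. We call $P$ the \emph{strong} and $Q$ the \emph{weak} relation. An instance is a finite list of constraints with weights summing to $1$. Each constraint applies one pair to a tuple of variables.

An algorithm has \emph{loss} $f(\eps)$ if, whenever some assignment into $A$ strongly satisfies weight at least $1-\eps$, it returns an assignment into $B$ that violates weak constraints of expected weight at most $f(\eps)$. The template is \emph{robust} if this can be done in polynomial time for each fixed $\eps$, with $f(\eps)\to0$.

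\subsection{Basic LP and SDP}

The \emph{basic linear program} asks for a distribution on $A$ for each variable and a distribution on $P$ for each constraint, with matching marginals. It \emph{decides} $\PCSP(\Gamma)$ if every feasible instance is weakly satisfiable.

A solution of the \emph{basic SDP} consists of a unit vector $\bv_0$, vectors $\bv_{X,a}$ for all variables $X$ and all $a\in A$, and a distribution $\mu_C$ on $A^k$ for each constraint $C$. For $X,X'$ in the scope of $C$, possibly equal, we require
\[
\langle\bv_{X,a},\bv_0\rangle=\Pr_{\mu_C}[X=a],\qquad
\langle\bv_{X,a},\bv_{X',a'}\rangle=\Pr_{\mu_C}[X=a,\ X'=a'].
\]
The \emph{error} of $C$ is $1-\mu_C(P)$. The \emph{value} is one minus the average error. A solution of nearly optimal value can be found in polynomial time~\cite{BGS25}. An instance of SDP value $1$ is feasible for the linear program.

The following two results were stated for CSPs. The first applies to PCSPs, as observed in~\cite{BGS25}. The second refers only to the strong relations.

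\begin{theorem}[\cite{Rag08}]\label{thm:rag}
Assume the UGC. Suppose that some instance of $\PCSP(\Gamma)$ has SDP value at least $1-\eps$, and that every assignment to it violates weak weight at least $\delta$. Then for every $\theta>0$ it is NP-hard to distinguish instances in which weight $1-\eps-\theta$ can be strongly satisfied from instances in which weight $1-\delta+\theta$ cannot be weakly satisfied.
\end{theorem}

\begin{theorem}[\cite{RS09}]\label{thm:rs}
Given an instance and $\eps>0$, one can identify variables in polynomial time so that the SDP value drops by at most $\eps$ and at most $\exp(\mathrm{poly}(k|A|/\eps))$ variables remain. Here $k$ is the largest arity.
\end{theorem}

\subsection{Analytical facts}

\begin{theorem}[Linearity test~\cite{BLR93}]\label{thm:blr}
Let $G$ be a map between finite abelian groups with $\Pr_{s,t}[G(s)+G(t)\ne G(s+t)]\le\delta<1/6$. Then $G$ agrees with a homomorphism on all but a $2\delta$ fraction of its domain.
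\end{theorem}

\begin{theorem}[Reverse hypercontractivity~\cite{MORSS06}]\label{thm:rev}
Let $z,z'$ be uniform $\varrho$-correlated points of $\{-1,1\}^R$, where $0\le\varrho<1$. If $U$ and $V$ both have measure $\mu$, then $\Pr[z\in U,\ z'\in V]\ge\mu^{2/(1-\varrho)}$.
\end{theorem}

Part (a) of the next lemma is the usual Fourier analysis of the linearity test~\cite{BCHKS96}.

\begin{lemma}\label{lem:fourier}
Let $s,t$ be independent and uniform in $\Z_L$.
\begin{enumerate}
\item[(a)] If $U:\Z_L\to\T$ satisfies $\E\|U(s)+U(t)-U(s+t)\|\le\tau$, then $\E\|U(t)-nt/L\|\le\sqrt\tau$ for some integer $n$.
\item[(b)] If $L\nmid n$, then $\E\|nt/L\|>1/7$.
\item[(c)] If $1/\eps\le|n|\le L/2$ and $t_0$ is uniform in $\{0,\dots,\lceil\eps L\rceil-1\}$, then $\E\|nt_0/L\|>1/13$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use $8\|\theta\|^2\le1-\cos2\pi\theta\le2\pi\|\theta\|$. For (a), let $u=e^{2\pi iU}$. Then
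\[
\sum_n|\hat u(n)|^2\operatorname{Re}\hat u(n)=\operatorname{Re}\E\big[u(s)u(t)\overline{u(s+t)}\big]\ge1-2\pi\tau .
\]
By Parseval's identity, $\operatorname{Re}\hat u(n)\ge1-2\pi\tau$ for some $n$. Hence $\E\|U(t)-nt/L\|^2\le\pi\tau/4$, which gives (a). In (b), the mean of $\cos(2\pi nt/L)$ is $0$, so $\E\|nt/L\|\ge1/(2\pi)$. In (c), summing a geometric series gives $|\E\,e^{2\pi int_0/L}|\le1/(2\eps|n|)\le1/2$, so $\E\|nt_0/L\|\ge1/(4\pi)$.
\end{proof}

\section{The Template}\label{sec:template}

\subsection{A system of simple equations}

Consider the conditions
\begin{equation}\label{eq:system}
F(n_1,w)=0,\qquad F(n_2,w')=0,\qquad (n_1-n_2)^2=1+z_1^2+z_2^2+z_3^2+z_4^2 .
\end{equation}
Introduce a new unknown for each intermediate value in the evaluation of both sides. This turns \eqref{eq:system} into a system $\cE$ in unknowns $n_1,\dots,n_d$ and the constant $n_0=1$. Each equation of $\cE$ is either \emph{additive}, $n_i+n_j=n_k$, or \emph{multiplicative}, $n_in_j=n_k$. There is a constant $D=D(F)\ge1$ for which the following hold.
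\begin{enumerate}
\item[(E1)] In any solution with all $|n_i|\le N$, the numbers $n_1,n_2$ are distinct elements of $S_F(N)$.
\item[(E2)] For $N\ge2$ and distinct $s,s'\in S_F(N)$, some solution has $n_1=s$, $n_2=s'$ and all $|n_i|\le N^D$.
\item[(E3)] If $F$ has an integer zero, then for each $L$ some integer vector with $n_1=n_2$ solves $\cE$ modulo $L$.
\end{enumerate}
Property (E1) is immediate, and (E2) follows from Lagrange's four-square theorem. For (E3), use the same zero of $F$ twice and write $L-1$ as a sum of four squares.

\subsection{Domains and relations}

Let $q$ be a large absolute constant, fixed in Section~\ref{sec:gap}, and put $\eta=10/q$.

The strong domain is $A=[3]^2\times\{0,1\}^2$. We write its elements as $(\pi,a,b)$. We call $\pi=(\pi_1,\pi_2)$ the \emph{label}, and say that it is \emph{proper} if $\pi_1\ne\pi_2$.

An element of the weak domain $B$ is a list of numbers
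\[
\alpha_i\in\tfrac1q\Z\cap[-1,1]\quad(0\le i\le d),\qquad h_{ijk}\in\tfrac1q\Z/\Z,
\]
with one entry $h_{ijk}$ for each multiplicative equation $n_in_j=n_k$ of $\cE$. Note that the $\alpha_i$ are real numbers, while the $h_{ijk}$ lie in $\T$.

A \emph{bit equation} $\ell$ is an equation $\sum_{l=1}^r\sigma_la_l=\omega$ over $\{0,1\}$, where $1\le r\le4$, $\sigma_l\in\{-1,1\}$ and $\omega\in\{-1,0,1\}$. The template $\Gamma_F$ has the following pairs of relations, for every bit equation $\ell$ and every $c\in\{1,2\}$.

\begin{description}
\item[$\Add_\ell(X_1,\dots,X_r)$.]
\emph{Strong:} the labels are equal, and the bits $a(X_l)$ satisfy $\ell$.\\
\emph{Weak:} $|\sum_l\sigma_l\alpha_0(X_l)-\omega|\le\eta$, and $\|\sum_l\sigma_l\alpha_i(X_l)\|\le\eta$ for all $i\ge1$.

\item[$\Sum(X)$.]
\emph{Strong:} the label is proper.\\
\emph{Weak:} $\|\alpha_i(X)+\alpha_j(X)-\alpha_k(X)\|\le\eta$ for each additive equation.

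\item[$\Right_\ell(Y_1,\dots,Y_r)$.]
\emph{Strong:} the labels are equal, the bits $a(Y_l)$ are equal, and the bits $b(Y_l)$ satisfy $\ell$.\\
\emph{Weak:} $\|\sum_l\sigma_lh_{ijk}(Y_l)\|\le\eta$ for each multiplicative equation.

\item[$\Left_\ell(Y_1,\dots,Y_r,X_1,\dots,X_r,X)$.]
\emph{Strong:} the labels are equal and proper, the bits $a(X_l)$ satisfy $\ell$, and $a(Y_l)=a(X_l)$ and $b(Y_l)=a(X)$ for all $l$.\\
\emph{Weak:} for each multiplicative equation,
\[
\Big\|\sum_l\sigma_lh_{ijk}(Y_l)-\omega\,\alpha_k(X)+\kappa\,\alpha_j(X)\Big\|\le\eta,
\]
where the \emph{carry} $\kappa$ is the integer nearest to $\sum_l\sigma_l\alpha_i(X_l)$, with ties rounded down.

\item[$\Link_c(X,X')$.]
\emph{Strong:} $\pi_c(X)=\pi_1(X')$ and $a(X)=a(X')$.\\
\emph{Weak:} $\|\alpha_c(X)-\alpha_1(X')\|\le\eta$.
\end{description}

Map $(\pi,a,b)$ to the list with $\alpha_0=a$ and all other entries $0$. This map sends every strong relation into its weak relation, so $\Gamma_F$ is a template.

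\subsection{The intended assignments}

\begin{definition}
Let $n\in\Z^{d+1}$ with $n_0=1$, let $\varphi\in[0,1)$, and let $x,y\in[0,1]$. Put $K_0=0$ and $K_i=\lfloor n_ix+\varphi\rfloor$ for $i\ge1$. We define $\col(n,\varphi,x,y)\in B$ by rounding each of
\[
\alpha_i=n_ix-K_i,\qquad h_{ijk}=K_i\,n_j\,y\bmod1
\]
to a nearest multiple of $1/q$.
\end{definition}

\begin{lemma}\label{lem:intended}
There is an absolute constant $c_1>0$ such that the following holds. Take a constraint and a distribution that satisfies its strong relation with probability at least $1-\gamma$. For each variable $X$ in its scope, let $x_X,y_X$ be the means of $a(X),b(X)$, and assign $\col(n^X,\varphi,x_X,y_X)$ to $X$. Suppose that all $|n_i^X|\le M$, that $M^2\gamma\le c_1$, and that:
\begin{enumerate}
\item[(a)] for $\Link_c$, we have $n^X_c=n^{X'}_1$, and for the other relations all $n^X$ equal one vector $n$;
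\item[(b)] for $\Sum$ and $\Left$, the vector $n$ solves $\cE$;
\item[(c)] for $\Right$, each $K_i$ is the same on all variables, and for $\Left$, $K_i(Y_l)=K_i(X_l)$ for all $i,l$.
\end{enumerate}
Then the weak relation holds. If $\gamma=0$ and all $x_X$ are multiples of $1/L$, then in (b) it is enough that $n$ solve $\cE$ modulo $L$.
\end{lemma}

\begin{proof}
Each linear equation that the strong relation imposes on the bits holds for their means up to $O(\gamma)$. We first check the weak relations before rounding, and write $\equiv$ for equality modulo $1$ up to $O(M^2\gamma)$.

For $\Add$, we have $\sum_l\sigma_l\alpha_i(X_l)\equiv n_i\omega\equiv0$. For $i=0$, this sum is $\omega+O(\gamma)$ as a real number. For $\Sum$, we have $\alpha_i+\alpha_j-\alpha_k\equiv(n_i+n_j-n_k)x_X\equiv0$. For $\Right$, we have $\sum_l\sigma_lh_{ijk}(Y_l)\equiv K_in_j\omega\equiv0$. For $\Link_c$, both sides are $\equiv n^X_cx_X$.

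For $\Left$, the real number $\sum_l\sigma_l\alpha_i(X_l)$ is within $O(M\gamma)$ of the integer
\[
\kappa=n_i\omega-\sum_l\sigma_lK_i(X_l).
\]
So this integer is the carry, also after rounding, and $|\kappa|\le4$. By (c) and (b),
\[
\sum_l\sigma_lh_{ijk}(Y_l)\equiv(n_i\omega-\kappa)\,n_jx_X\equiv\omega n_kx_X-\kappa n_jx_X\equiv\omega\,\alpha_k(X)-\kappa\,\alpha_j(X).
\]

Rounding changes each tested expression by at most $9/(2q)<\eta/2$. For small $c_1$, the error $O(M^2\gamma)$ is also below $\eta/2$. Finally, we used (b) only to see that $(n_i+n_j-n_k)x_X$ and $(n_in_j-n_k)x_X$ are integers. This proves the last sentence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 3]
If the linear program is feasible, it has a rational solution. Let $L$ be a common denominator, and take $n$ from (E3). Assign $\col(n,0,x_X,y_X)$ to every variable $X$. Lemma~\ref{lem:intended} applies to every constraint with $\gamma=0$. Condition (c) holds because bits that are required to be equal have equal means.
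\end{proof}

\section{The Robust Algorithm}\label{sec:alg}

In this section we prove part 1 of Theorem~\ref{thm:main}. Put
\[
c=\frac1{20+10D},\qquad N=\eps^{-c},\qquad M=N^D,\qquad m=\nu_F(N)\le2N+1 .
\]
The claimed bound is trivial when $m$ is bounded by a constant. So we may assume that $m$, and hence $1/\eps$, is large.

\subsection{The algorithm}

The third step is the rounding scheme of Frieze and Jerrum~\cite{FJ97} and Karger, Motwani, and Sudan~\cite{KMS98}.
\begin{enumerate}
\item List $S_F(N)$ by exhaustive search. For each ordered pair of distinct $s,s'\in S_F(N)$, fix a solution $n(s,s')$ as in (E2). Also put $n(s,s)=(1,s,s,0,\dots,0)$.
\item Find an SDP solution of value at least $1-2\eps$. For each variable $X$ and each $p\in\{1,2\}$, form the vector
\[
\bz_{X,p}=\sum_{(\pi,a,b)\in A}\bv_{X,(\pi,a,b)}\otimes\bs_{\pi_p}.
\]
\item Draw independent standard Gaussian vectors $\bg_s$ for $s\in S_F(N)$. Let $s_{X,p}$ be the value of $s$ that maximizes $\langle\bg_s,\bz_{X,p}\rangle$.
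\item Draw one uniform $\varphi\in[0,1)$. Assign $\col(n(s_{X,1},s_{X,2}),\varphi,x_X,y_X)$ to $X$, where $x_X,y_X$ are the means of $a(X),b(X)$ in the SDP solution.
\end{enumerate}
The first step takes time $N^{O_F(1)}$, so the running time is as claimed.

\subsection{Analysis}

Constraints of error more than $\sqrt\eps$ have total weight at most $2\sqrt\eps$. Fix a constraint $C$ of error $\gamma\le\sqrt\eps$. Then $M^2\gamma\le\eps^{3/10}\le c_1$, so we only need to bound the probability that one of the conditions of Lemma~\ref{lem:intended} fails. For $X,X'$ in the scope of $C$,
\begin{equation}\label{eq:inner}
\langle\bz_{X,p},\bz_{X',p'}\rangle=1-\tfrac32\Pr_{\mu_C}[\pi_p(X)\ne\pi_{p'}(X')].
\end{equation}
In particular, the $\bz_{X,p}$ are unit vectors.

\paragraph{Condition (a).}
Suppose that the strong relation requires $\pi_p(X)=\pi_{p'}(X')$. By \eqref{eq:inner}, the two vectors are at distance at most $\sqrt{3\gamma}$. If they have different maximizers, then one of the random hyperplanes $(\bg_s-\bg_{s'})^\perp$ separates them. This has probability $O(m^2\sqrt\gamma)=O(m^2\eps^{1/4})$.

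\paragraph{Condition (b).}
Here the strong relation requires a proper label, so $\|\bz_{X,1}+\bz_{X,2}\|_2^2\le1+3\gamma$ by \eqref{eq:inner}. The condition can fail only if $s_{X,1}=s_{X,2}$.

Choose $t$ so that a standard Gaussian exceeds $t$ with probability $(4\ln m)/m$. The standard Gaussian tail bounds give $t^2\le2\ln m$ and $e^{-t^2/2}=O(m^{-1}\log^{3/2}m)$. Each of the two maxima is at most $t$ with probability at most $m^{-4}$. If both exceed $t$ and are attained at the same $s$, then $\langle\bg_s,\bz_{X,1}+\bz_{X,2}\rangle>2t$. Since $\gamma t^2=O(1)$, we get
\[
\Pr[s_{X,1}=s_{X,2}]\le2m^{-4}+m\exp\Big(-\frac{2t^2}{1+3\gamma}\Big)=O(m^{-3}\log^6m).
\]

\paragraph{Condition (c).}
Assume that (a) holds. Bits that are required to be equal have means within $\gamma$ of each other. So the numbers $\lfloor n_ix+\varphi\rfloor$ differ for some $i$ with probability $O_F(M\gamma)=O_F(M\sqrt\eps)$ over $\varphi$.

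\medskip
By the choice of $c$, both $m^2\eps^{1/4}$ and $M\sqrt\eps$ are $O(m^{-3})$. The expected violated weight is therefore $O_F(m^{-3}\log^6m)$. \qed

\section{The Integrality Gap}\label{sec:gap}

We now prove part 2 of Theorem~\ref{thm:main}. Decreasing $\eps$ slightly, without changing $\lfloor1/\eps\rfloor$, we may assume that it is rational. Put $m=\nu_F(1/\eps)$, and fix a prime $L>3/\eps^2$.

We identify $\Z_L$ with $\{0,\dots,L-1\}$ and write $\oplus$ for its addition. Thus
\[
s+t=(s\oplus t)+\omega(s,t)L,\qquad\omega(s,t)\in\{0,1\}.
\]

\subsection{Simulating a number by two bits}

Consider a Euclidean space with a distinguished unit vector $\bv_0$. An \emph{event} is a vector $\bu$ with $\|\bu\|_2^2=\langle\bu,\bv_0\rangle$. It represents a bit whose two SDP vectors are $\bu^{(1)}=\bu$ and $\bu^{(0)}=\bv_0-\bu$. For $x\in[0,1]$ and a unit vector $\be\perp\bv_0$, the vector
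\[
\bu(x,\be)=x\bv_0+\sqrt{x(1-x)}\,\be
\]
is an event. We work in the free abelian group generated by one symbol $[\bu]$ for each event and one more symbol $\one$.

\begin{definition}
An expression $\sum_{l=1}^r\sigma_l[\bu_l]-\omega\one$ is a \emph{valid relation} if some distribution on the solutions of the bit equation $\sum_l\sigma_la_l=\omega$ has $\E[a_la_{l'}]=\langle\bu_l,\bu_{l'}\rangle$ for all $l,l'$.
\end{definition}

The negative of a valid relation is valid. Define
\[
W(x,\be)=[\bu(x,\be)]+[\bu(x,-\be)].
\]
The two vectors in this formal sum add up to $2x\bv_0$. The next lemma shows that valid relations can forget the direction $\be$.

\begin{lemma}\label{lem:rotate}
Let $\bv_0,\be,\be',\be''$ be orthonormal. Then $W(x,\be)-W(x,\be')$ is a sum of two valid relations in their span.
\end{lemma}

\begin{proof}
Put $\mathbf d=\bu(x,\be)-\bu(x,\be')$ and
\[
\bw^\pm=\tfrac12(\bv_0\pm\mathbf d)+\tfrac12\sqrt{1-2x(1-x)}\,\be''.
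\]
Let $a,a'$ be independent bits of mean $x$, and let $\zeta$ be an independent uniform sign. The random variables
\[
c^\pm=\tfrac12\big(1\pm(a-a')\big)+\tfrac12\zeta\cdot1_{a=a'}
\]
are bits, and $a-a'-c^++c^-=0$. The variable $\zeta\cdot1_{a=a'}$ is orthogonal to $1,a,a'$ and has second moment $1-2x(1-x)$. So $1,a,a',c^+,c^-$ have the same Gram matrix as $\bv_0,\bu(x,\be),\bu(x,\be'),\bw^+,\bw^-$. Hence
\[
[\bu(x,\be)]-[\bu(x,\be')]-[\bw^+]+[\bw^-]
\]
is a valid relation. Replacing $\be,\be'$ by $-\be,-\be'$ negates $\mathbf d$, and therefore swaps $\bw^+$ and $\bw^-$. In the sum of the two relations, these symbols cancel.
\end{proof}

Let $H$ have the orthonormal basis $\bv_0,\be,\bff_1,\bff_2,\bff_3$. For $s,t\in\Z_L$, define
\[
E(t)=W\big(t/(2L),\be\big),\qquad\rho(s,t)=E(s)+E(t)-E(s\oplus t)-\omega(s,t)\one .
\]

\begin{lemma}\label{lem:derive}
Each $\rho(s,t)$ is a sum of at most $17$ valid relations in $H$.
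\end{lemma}

\begin{proof}
Let $x,y\ge0$ with $x+y\le1$. Take bits $a,a'$ of means $x,y$ that are never both $1$. Embed the span of $a-x$ and $a'-y$ isometrically in the span of $\bff_1,\bff_2$. This gives unit vectors $\bff,\bff',\bff''$ in that plane for which
\[
[\bu(x,\bff)]+[\bu(y,\bff')]-[\bu(x+y,\bff'')]
\]
is valid. The same holds with all three directions negated. So $W(x,\bff)+W(y,\bff')-W(x+y,\bff'')$ is a sum of two valid relations. Now apply Lemma~\ref{lem:rotate} three times, with $\be''=\bff_3$. It follows that
\begin{equation}\label{eq:add}
W(x,\be)+W(y,\be)-W(x+y,\be)
\end{equation}
is a sum of eight valid relations.

If $\omega(s,t)=0$, we are done. Otherwise, $\rho(s,t)$ is the sum of three terms. The first is \eqref{eq:add} for $(x,y)=(s/2L,\,t/2L)$. The second is the negative of \eqref{eq:add} for $(x,y)=((s\oplus t)/2L,\,1/2)$. The third is $W(1/2,\be)-\one$, which is valid because its two events are complementary.
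\end{proof}

We need two independent copies of $H$. Work in $H\otimes H$, with distinguished vector $\bv_0\otimes\bv_0$. An event $\bu\in H$ has a \emph{left copy} $\bu\otimes\bv_0$ and a \emph{right copy} $\bv_0\otimes\bu$. Write $E_1(t),E_2(t)$ for the left and right copies of $E(t)$, and $\rho_1(s,t)$ for the left copy of $\rho(s,t)$. By Lemma~\ref{lem:rotate}, $E_1(t)-E_2(t)$ is a sum of two valid relations in $H\otimes H$.

We fix one decomposition into valid relations for each of these expressions. For $\rho_1(s,t)$, we use the left copy of the decomposition of $\rho(s,t)$.

\subsection{The outer graph}

The outer graph is a noisy hypercube, as in~\cite{KKMO07}. Its vertices are the points of $\{-1,1\}^R$. A random edge is $\xi=(z,z')$, where $z$ is uniform and $-z'$ is $\frac{1-\eps}2$-correlated with $z$. We condition on
\[
\varrho_\xi:=\langle z,z'\rangle/R\in[-\tfrac12,-\tfrac12+\eps].
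\]
We take $R$ so large that this event fails with probability at most $\frac12(m+1)^{-3}$.

\begin{lemma}\label{lem:outer}
In every coloring of the vertices with $m+1$ colors, the monochromatic edges have weight at least $\frac12(m+1)^{-3}$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:rev} to a color class $U$ of measure $\mu$ and to $V=-U$. Before conditioning, the edges inside $U$ have weight at least $\mu^4$. By convexity, the sum over all classes is at least $(m+1)^{-3}$. Conditioning removes at most half of this amount.
\end{proof}

Let $\bp_0$ be a unit vector orthogonal to $\R^R\otimes\R^2$. For a vertex $z$ and $c\in[3]$, put
\[
\bp_{z,c}=\tfrac13\bp_0+\tfrac{\sqrt2}{3\sqrt R}\,z\otimes\bs_c .
\]
For fixed $z$, these three vectors are orthogonal and sum to $\bp_0$. For an edge $\xi=(z,z')$, the number $\mu_\xi(c,c'):=\langle\bp_{z,c},\bp_{z',c'}\rangle$ equals $(1+2\varrho_\xi)/9$ if $c=c'$, and $(1-\varrho_\xi)/9$ otherwise. So $\mu_\xi$ is a distribution on labels, and a label drawn from it is improper with probability at most $2\eps/3$.

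The map that sends the indicator of $\pi_1=c$ to $\bp_{z,c}$, and the indicator of $\pi_2=c$ to $\bp_{z',c}$, preserves inner products. Adding dimensions if needed, extend it to an isometric embedding of $L^2(\mu_\xi)$. Let $\bp_{\xi,\pi}$ be the image of the indicator of the label $\pi$.

\subsection{The instance}

There are three kinds of variables. In the following list of their SDP vectors, every vector that is not mentioned is zero. The distinguished unit vector is $\bp_0\otimes\bv_0\otimes\bv_0$.
\begin{itemize}
\item $X_\xi(\bu)$, for an edge $\xi$ and an event $\bu\in H\otimes H$. The value $(\pi,a,0)$ has vector $\bp_{\xi,\pi}\otimes\bu^{(a)}$.
\item $Y_\xi(\bu,\bu')$, for an edge $\xi$ and events $\bu,\bu'\in H$. The value $(\pi,a,b)$ has vector $\bp_{\xi,\pi}\otimes\bu^{(a)}\otimes\bu'^{(b)}$.
\item $X_z(\bu)$, for a vertex $z$ and an event $\bu\in H\otimes H$. The value $((c,c),a,0)$ has vector $\bp_{z,c}\otimes\bu^{(a)}$.
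\end{itemize}

To draw a constraint, first draw an edge $\xi=(z,z')$. Then draw $s,t,s',t'\in\Z_L$ and $t_0\in\{0,\dots,\lceil\eps L\rceil-1\}$, independently and uniformly. Finally, choose a uniformly random constraint from the list below. To \emph{check} an expression means to include $\Add_\ell(X_\xi(\bu_1),\dots,X_\xi(\bu_r))$ for each valid relation in its decomposition, where $\ell$ is the bit equation of that relation.
\begin{enumerate}
\item[(T1)] Check $\rho_1(s,t)$ and $E_1(t)-E_2(t)$.
\item[(T2)] Check $\rho_1(s,t_0)$. For both events $\bu$ of $E_1(t_0)$, include $\Add_{a_1=0}(X_\xi(\bu))$.
\item[(T3)] For both events $\bu$ of $E_1(t)$, include $\Sum(X_\xi(\bu))$.
\item[(T4)] For both events $\bu$ of $E(t)$, and each valid relation $\sum_l\sigma_l[\bu_l]-\omega\one$ in $\rho(s',t')$, include $\Right_\ell(Y_\xi(\bu,\bu_1),\dots,Y_\xi(\bu,\bu_r))$.
\item[(T5)] For both events $\bu$ of $E(t')$, and each valid relation $\sum_l\sigma_l[\bu_l]-\omega\one$ in $\rho(s,t)$, include $\Left_\ell$ with
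\[
Y_l=Y_\xi(\bu_l,\bu),\qquad X_l=X_\xi(\bu_l\otimes\bv_0),\qquad X=X_\xi(\bv_0\otimes\bu).
\]
\item[(T6)] For both events $\bu$ of $E_1(t)$, include $\Link_1(X_\xi(\bu),X_z(\bu))$ and $\Link_2(X_\xi(\bu),X_{z'}(\bu))$.
\end{enumerate}
Only finitely many variables occur. The length of the list is bounded by an absolute constant.

\begin{lemma}\label{lem:complete}
The instance has SDP value at least $1-\eps$.
\end{lemma}

\begin{proof}
For each constraint, draw the label from $\mu_\xi$. Independently, draw the bits from the distribution that witnesses the valid relation involved. If the constraint has only one event, draw a single bit with the mean of that event. In (T4) and (T5), also draw an independent bit for $\bu$.

Inner products of tensor products multiply, so these distributions match the vectors. A strong relation can fail in only two ways. The label may be improper in (T3) or (T5), which has probability at most $2\eps/3$. Or the bit may be $1$ in a unary constraint of (T2), which has probability $t_0/(2L)\le\eps/2$.
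\end{proof}

\subsection{Soundness Analysis}

Fix an assignment into $B$. Call an edge $\xi$ \emph{good} if a constraint drawn for $\xi$ is violated with probability at most $\delta_0$, where $\delta_0$ is a small absolute constant.

For a vertex $z$, let $\beta_z(t)$ be the sum of $\alpha_1(X_z(\bu))$ over the two events $\bu$ of $E_1(t)$. Color $z$ with $n\in S_F(1/\eps)$ if $\E_t\|\beta_z(t)-nt/L\|<1/14$. By Lemma~\ref{lem:fourier}(b), at most one $n$ qualifies. If none does, color $z$ with an extra color $\bot$.

\begin{proposition}\label{prop:decode}
If $\eta$ and $\delta_0$ are sufficiently small absolute constants, then no good edge is monochromatic.
\end{proposition}

This proposition fixes $q$. Together with Lemma~\ref{lem:outer}, it shows that every assignment violates weight at least $\frac{\delta_0}2(m+1)^{-3}$. With Lemma~\ref{lem:complete}, this proves part 2 of Theorem~\ref{thm:main}.

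\begin{proof}[Proof of Proposition~\ref{prop:decode}]
Fix a good edge $\xi=(z,z')$. In this proof, $o(1)$ denotes a quantity that tends to $0$ as $\eta,\delta_0\to0$, at a rate independent of $F$, $\eps$, $L$, the edge, and the assignment. We write $U\approx V$ if $\E\|U-V\|=o(1)$, where the expectation is over $s,t,s',t',t_0$. With probability $1-O(\delta_0)$, all constraints in the list are weakly satisfied.

Let $\alpha_i(t)\in[-2,2]$ be the sum of $\alpha_i(X_\xi(\bu))$ over the two events of $E_1(t)$. Define $\alpha_i'(t)$ in the same way from $E_2(t)$. When we add up the weak constraints along a decomposition, all auxiliary events cancel, and the total error is $O(\eta)$.

\paragraph{Step 1: frequencies.}
For $i\ge1$, (T1) gives $\alpha_i(s)+\alpha_i(t)\approx\alpha_i(s\oplus t)$. By Lemma~\ref{lem:fourier}(a), there is an integer $n_i$ with $|n_i|\le L/2$ and
\begin{equation}\label{eq:freq}
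\alpha_i(t)\approx n_it/L .
\end{equation}

For $i=0$, consider the bounded real function $J(t)=\alpha_0(t)-t/L$. By (T1), the real number $J(s)+J(t)-J(s\oplus t)$ is $O(\eta)$ with probability $1-O(\delta_0)$. Since $s$, $t$ and $s\oplus t$ are pairwise independent, its second moment is $3\Var J+(\E J)^2\ge\E J^2$. So $\E J^2=o(1)$, and \eqref{eq:freq} also holds for $i=0$ with $n_0=1$.

The second check in (T1) gives $\alpha'_i(t)\approx\alpha_i(t)\approx n_it/L$ for all $i$.

\paragraph{Step 2: the frequencies are small.}
Both $s$ and $s\oplus t_0$ are uniform. So \eqref{eq:freq} and (T2) give
\[
n_it_0/L\approx\alpha_i(s\oplus t_0)-\alpha_i(s)\approx\alpha_i(t_0)\approx0 .
\]
By Lemma~\ref{lem:fourier}(c), $|n_i|<1/\eps$ for all $i$. Since $L>3/\eps^2$, any equation of $\cE$ that $n$ satisfies modulo $L$ also holds over $\Z$.

\paragraph{Step 3: additive equations.}
For an additive equation, (T3) and \eqref{eq:freq} give $(n_i+n_j-n_k)t/L\approx0$. By Lemma~\ref{lem:fourier}(b), the equation holds modulo $L$.

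\paragraph{Step 4: multiplicative equations.}
Fix a multiplicative equation $n_in_j=n_k$ of $\cE$. Let $Z(t,t')\in\T$ be the sum of the four values $h_{ijk}(Y_\xi(\bu,\bu'))$, with $\bu$ in $E(t)$ and $\bu'$ in $E(t')$. By (T4),
\[
Z(t,s')+Z(t,t')\approx Z(t,s'\oplus t').
\]
Apply Lemma~\ref{lem:fourier}(a) for each $t$, and average using the concavity of the square root. We obtain $\gamma:\Z_L\to\Z_L$ with
\begin{equation}\label{eq:gamma}
Z(t,t')\approx\gamma(t)\,t'/L .
\end{equation}

Let $\kappa(s,t)$ be the integer nearest to $\alpha_i(s)+\alpha_i(t)-\alpha_i(s\oplus t)$. Then $|\kappa(s,t)|\le6$. Suppose that the constraints of (T1) and (T5) are all satisfied. By (T1), for each valid relation in $\rho(s,t)$, the sum $\sum_l\sigma_l\alpha_i(X_l)$ is within $\eta$ of the carry of the corresponding $\Left$ constraint. There are at most $17$ relations, so these carries add up to $\kappa(s,t)$. The constants $\omega$ of the relations add up to $\omega(s,t)$. Summing the constraints of (T5) therefore gives
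\[
Z(s,t')+Z(t,t')-Z(s\oplus t,t')\approx\omega(s,t)\,\alpha'_k(t')-\kappa(s,t)\,\alpha'_j(t').
\]
Substitute \eqref{eq:gamma} and the conclusion of Step 1, and apply Lemma~\ref{lem:fourier}(b) in the variable $t'$. For a $1-o(1)$ fraction of the pairs $(s,t)$, we get
\begin{equation}\label{eq:cocycle}
\gamma(s)+\gamma(t)-\gamma(s\oplus t)\equiv\omega(s,t)\,n_k-\kappa(s,t)\,n_j\pmod L .
\end{equation}

Next we compute the carry. Let $K(t)$ be the integer nearest to $n_it/L-\alpha_i(t)$. By \eqref{eq:freq}, the real number $\alpha_i(t)$ is within $1/10$ of $n_it/L-K(t)$ for a $1-o(1)$ fraction of $t$. So for a $1-o(1)$ fraction of the pairs,
\begin{equation}\label{eq:carry}
\kappa(s,t)=\omega(s,t)\,n_i-K(s)-K(t)+K(s\oplus t).
\end{equation}
Put $\Delta=n_k-n_in_j$, and let $g(t)=\gamma(t)-n_jK(t)\in\Z_L$. Whenever \eqref{eq:cocycle} and \eqref{eq:carry} both hold,
\[
g(s)+g(t)-g(s\oplus t)\equiv\omega(s,t)\,\Delta\pmod L .
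\]
Define $G:\Z_L\to\Z_{L^2}$ by $G(t)=L\,g(t)-\Delta t$ for $t\in\{0,\dots,L-1\}$. For the same pairs,
\[
G(s)+G(t)-G(s\oplus t)=L\,\omega(s,t)\,\Delta-\Delta\,\omega(s,t)\,L=0 .
\]
By Theorem~\ref{thm:blr}, $G$ agrees with a homomorphism at some $t\ne0$. Every homomorphism $\Z_L\to\Z_{L^2}$ takes values that are multiples of $L$. Hence $L$ divides $\Delta t$. Since $L$ is prime, it divides $\Delta$, and the equation holds modulo $L$.

\paragraph{Step 5: the endpoints.}
By Steps 2--4, $n$ is an integer solution of $\cE$ with all $|n_i|\le1/\eps$. By (E1), $n_1$ and $n_2$ are distinct elements of $S_F(1/\eps)$. By (T6), $\beta_z(t)\approx n_1t/L$ and $\beta_{z'}(t)\approx n_2t/L$. So $z$ has color $n_1$ and $z'$ has color $n_2$.
\end{proof}

\section{Slow Loss and Undecidability}\label{sec:cons}

We make the standard assumptions throughout this section. Apply Theorem~\ref{thm:rag} to the instance of Section~\ref{sec:gap} with parameter $\eps/2$. For every $\eps$, each polynomial-time algorithm for $\PCSP(\Gamma_F)$ then has
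\begin{equation}\label{eq:lower}
f(\eps)=\Omega\big((1+\nu_F(2/\eps))^{-3}\big).
\end{equation}
For a randomized algorithm, this uses Markov's inequality. Together with the algorithm of Section~\ref{sec:alg}, it follows that $\Gamma_F$ is robust exactly when $\nu_F$ is unbounded.

We use the Davis--Putnam--Robinson--Matiyasevich (DPRM) theorem~\cite{Dav73}. From a machine that enumerates a set $S$ of natural numbers, one can compute $F$ with $\bigcup_NS_F(N)=S$. Integer unknowns can replace natural ones by the four-square theorem.

\subsection{Proof of Theorem~\ref{thm:slow}}

\paragraph{Iterated logarithms.}
Let $y_1<y_2<\cdots$ be the positive values of $y$ in solutions of $x^2-3y^2=1$. Then $y_k=2^{\Theta(k)}$. Moreover, $y_k^2$ divides $y_{ky_k}$, and if $y_k^2$ divides $y_l$ then $y_k$ divides $l$~\cite[Section~2]{Dav73}. So for large $k$, the least $y_l$ divisible by $y_k^2$ has size $\exp(y_k^{\Theta(1)})$.

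Let $F$ be a sum of squares expressing
\[
s=u_1,\qquad x_i^2-3u_i^2=1\ \ (i\le j),\qquad u_{i+1}=u_i^2v_i\ \ (i<j),\qquad u_j^2=1+\textstyle\sum_{l=1}^4z_l^2 .
\]
The possible values of $s$ are $\pm y_k$. For $s=\pm y_k$, the size $N$ of the smallest solution satisfies $\log^{(j)}N=\Theta(k)$. Thus $\nu_F(N)=\Theta(\log^{(j)}N)$. Part 1 of Theorem~\ref{thm:main} and \eqref{eq:lower} now give the optimal loss $(\log^{(j)}(1/\eps))^{-3+o(1)}$.

\paragraph{The function $\log^*$.}
The DPRM theorem is provable in $I\Delta_0+\exp$~\cite{GD82}. By Parikh's theorem~\cite{Par71}, every elementary-time decidable set therefore has a Diophantine definition whose witnesses are bounded by a fixed iterate of the exponential function applied to $s$. Apply this to the set $\{2,2^2,2^{2^2},\dots\}$. We get $\nu_F(N)=\log^*N+O(1)$, and conclude as before.

\paragraph{Arbitrary computable rates.}
Compute integers $2\le s_1<s_2<\cdots$ with $g(\lfloor s_m/2\rfloor)\le m^{-4}$, and let $F$ define the set of all $s_m$. Then $\nu_F$ is unbounded, so $\Gamma_F$ is robust. Let $\eps=1/k$ and $m=\nu_F(2k)$. For large $k$ we have $m\ge1$ and $s_m\le2k$, so $g(k)\le m^{-4}$. By \eqref{eq:lower}, the loss is $\Omega(m^{-3})$. This exceeds $g(k)$ for all large $k$, since $m\to\infty$. \qed

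\subsection{Proof of Theorem~\ref{thm:undec}}

The upper bound is a direct consequence of known results.

\begin{proposition}\label{prop:fold}
The set of robust templates is in $\Pi^0_2$. Every robust template has a robust algorithm whose loss is bounded by a computable function that tends to $0$.
\end{proposition}

\begin{proof}
For rational $\eps,\delta>0$, let $C(\Gamma,\eps,\delta)$ be the following statement: every weighted instance that has SDP value at least $1-2\eps$, and no more variables than the bound in Theorem~\ref{thm:rs}, has an assignment of weak value at least $1-\delta$. This is a first-order statement about the real numbers, so it is decidable.

If it holds, then loss $\delta$ is achievable at $\eps$: identify variables by Theorem~\ref{thm:rs}, and search exhaustively. If it fails for some $\delta$ and every $\eps$, then $\Gamma$ is not robust, by Theorem~\ref{thm:rag}. So $\Gamma$ is robust if and only if $\forall\delta\,\exists\eps\ C(\Gamma,\eps,\delta)$. In that case, a suitable $\eps$ can be found from $\delta$ by search.
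\end{proof}

For hardness, take a Turing machine, and let $S$ consist of $0$ and the natural numbers that the machine accepts. Compute a polynomial $F$ that defines $S$. By part 3 of Theorem~\ref{thm:main}, the basic linear program decides $\PCSP(\Gamma_F)$. The template is robust if and only if $S$ is infinite, which is a $\Pi^0_2$-complete property of the machine.

For the last statement, take any integer polynomial $F_0(w)$, and let $F(s,w)=s\,F_0(w)$. This has a zero with $s=0$, so the linear program decides $\PCSP(\Gamma_F)$. If $F_0$ has an integer zero, then $\nu_F(N)\ge N$ for large $N$, and the loss is $\eps^{\Omega(1)}$. Otherwise $\nu_F=1$, and the template is not robust. Distinguishing the two cases would solve Hilbert's tenth problem. \qed

\section{Conclusion}\label{sec:concl}

Robust CSPs have a decidable description and a common bound on their loss. Robust promise CSPs have neither, even when the exact problem is solved by linear programming. Classification theorems must therefore restrict the templates or use non-effective criteria. We close with three questions.

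\begin{itemize}
\item The weak domain of $\Gamma_F$ grows with $F$. Is robustness decidable when both domains are Boolean? Is about $1/\log(1/\eps)$ the worst possible loss there?
\item Theorem~\ref{thm:main} determines the loss only up to a polynomial change in $\eps$, so it does not identify polynomial exponents. For which real $\theta$ is $\eps^{\theta+o(1)}$ the optimal loss of some PCSP?
\item Which natural conditions on polymorphisms guarantee a uniform rate? Our intended assignments use periodic functions of unbounded frequency. Rounding schemes that are semialgebraic of bounded complexity seem a natural class to study first.
\end{itemize}

\end{document}
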